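\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4,bm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\vv}[1]{\mathbf{#1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}

\begin{document}

\title{\bf Diophantine approximation on hypersurfaces and Jarn\'ik's theorem without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cM$ be a smooth hypersurface of dimension $d\ge91$ with non-vanishing Gaussian curvature, and let $\frac d2+1+\frac2d<s\le d$. We prove that the $\psi$-approximable points of $\cM$ have zero or full Hausdorff $s$-measure according as $\sum q^{d-s}\psi(q)^{s+1}$ converges or diverges. No assumption is made on $\psi$, and an arbitrary shift depending on $q$ is allowed. This is the counterpart for hypersurfaces of the Hausdorff measure form of Gallagher's theorem in the Duffin--Schaeffer problem. It gives a dimension formula for approximation with denominators from any prescribed infinite set. The convergence half holds for all $s>\frac d2$, and both halves can fail for $s<\frac d2$. The proof combines the Mass Transference Principle with a sharp count of rational points that have a fixed denominator and lie near $\cM$.
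\end{abstract}

\section{Introduction}

In what follows $\psi:\N\to[0,\infty)$ is an arbitrary function and $\Theta=(\bm\theta_q)_{q\in\N}$ is an arbitrary sequence in $\R^n$. Let $\cS_n(\psi,\Theta)$ be the set of $\vv y\in\R^n$ for which
\begin{equation}\label{def}
\|q\vv y-\bm\theta_q\|<\psi(q)
\end{equation}
has infinitely many solutions $q\in\N$. Here $\|\cdot\|$ is the distance to the nearest integer point in the supremum norm. When every $\bm\theta_q$ is zero we write $\cS_n(\psi)$.

The theorems of Khintchine and Jarn\'ik determine the Lebesgue and Hausdorff measures of $\cS_n(\psi)$ for monotonic $\psi$. To remove monotonicity is the problem of Duffin and Schaeffer, solved in its various forms by Gallagher \cite{Gal}, Pollington \& Vaughan \cite{PV} and Koukoulopoulos \& Maynard \cite{KM}. Together with the Mass Transference Principle of Beresnevich \& Velani \cite{Mass}, Gallagher's theorem shows that for $n\ge2$, $0<\sigma\le n$ and any $\psi$,
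\begin{equation}\label{ambient}
\cH^\sigma\big(\cS_n(\psi)\cap[0,1]^n\big)=
\begin{cases}
0&\text{if }\sum_q q^{n-\sigma}\psi(q)^\sigma<\infty,\\[1ex]
\cH^\sigma([0,1]^n)&\text{if }\sum_q q^{n-\sigma}\psi(q)^\sigma=\infty.
\end{cases}
\end{equation}
As usual, $\cH^\sigma$ is Hausdorff $\sigma$-measure and $\dim$ will be Hausdorff dimension. Since $\psi$ may vanish, \eqref{ambient} covers denominators restricted to primes, to squares, or to any other set. In particular it contains the dimension formulae of Borosh \& Fraenkel \cite{BF} and Rynne \cite{Ry}.

Now confine $\vv y$ to a submanifold $\cM$ of $\R^n$. For monotonic $\psi$ the theory is well developed. Khintchine's theorem holds on all non-degenerate manifolds \cite{B12,BD,BY}. For curved hypersurfaces of dimension $d=n-1$, Jarn\'ik's theorem for $\cH^s$ is known in the range $s>d/2$. See \cite{BDV,VV} for planar curves. In higher dimensions the convergence half is due to Huang \cite{Huang} and the divergence half, for analytic $\cM$, to Beresnevich \cite{B12}. In a different direction, Beresnevich, Lee, Vaughan \& Velani \cite{BLVV} obtained the expected lower bound for the dimension on any $C^2$ manifold. They did so by applying the Mass Transference Principle to a Dirichlet type theorem, and they asked whether this route can accommodate less regular functions $\psi$ and inhomogeneous problems.

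All of these arguments let $q$ run over a long interval, and much less is known for general $\psi$. On the convergence side, Beresnevich, Vaughan, Velani \& Zorin \cite{BVVZ} counted rational points with one denominator at a time. For curved hypersurfaces their estimate is sufficient when $s>\frac d2+\frac{d+2}{2d+2}$. On the divergence side there is no Dirichlet theorem for a general set of denominators, so one has to control the interaction of individual pairs of denominators. We know of no published divergence theorem for arbitrary $\psi$ and $s<d$ on a general class of curved manifolds.

Our purpose is to prove the analogue of \eqref{ambient} for curved hypersurfaces of large dimension. Call a $C^\infty$ hypersurface \emph{admissible} if its Gaussian curvature is nowhere zero and, at each point, at least $46$ of its principal curvatures have the same sign. The second condition follows from the first if $d\ge91$, and also if $d\ge46$ and the hypersurface is convex.

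\begin{thm}\label{main}
Let $\cM\subset\R^n$ be an admissible hypersurface of dimension $d=n-1$, and let $\psi$ and $\Theta$ be arbitrary. If
\begin{equation}\label{range}
\tfrac d2+1+\tfrac2d<s\le d,
\end{equation}
then
\begin{equation}\label{law}
\cH^s\big(\cS_n(\psi,\Theta)\cap\cM\big)=
\begin{cases}
0&\text{if }\sum_q q^{d-s}\psi(q)^{s+1}<\infty,\\[1ex]
\cH^s(\cM)&\text{if }\sum_q q^{d-s}\psi(q)^{s+1}=\infty.
\end{cases}
\end{equation}
The convergence half holds whenever $\frac d2<s\le d$.
\end{thm}

The series in \eqref{law} is that in \eqref{ambient} with $\sigma=s+1$. Thus, for every $\psi$ at once, intersecting with $\cM$ costs exactly one dimension. The range for convergence is optimal up to its endpoint. The range for divergence falls short of the best possible by at most $1+\frac2d$; see Remark~\ref{sharp}.

We first describe the tools and deduce the convergence half. A more general divergence statement, which takes the sparseness of the denominators into account, follows in \S\ref{general}.

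\section{The main ingredients}\label{ingredients}

We write $e(t)=e^{2\pi it}$. The symbol $|\cdot|$ denotes the Euclidean norm of a vector and the Lebesgue measure of a set. For a ball $B$, we let $cB$ be the concentric ball with $c$ times the radius. We need the following form of \cite[Theorem~2]{Mass}; see also \cite[Theorem~2]{BLVV}.

\begin{thm}[Mass Transference Principle]\label{mtp}
Let $\cU\subset\R^d$ be open, let $0<s\le d$, and let $\vv x_i\in\cU$ and $r_i\to0$. If $\limsup B(\vv x_i,r_i^{s/d})$ has full Lebesgue measure in $\cU$, then every ball $B\subset\cU$ satisfies
$$
\cH^s\big(B\cap\limsup B(\vv x_i,r_i)\big)=\cH^s(B).
$$
\end{thm}

Our statements are local. After permuting coordinates we may therefore assume that
$$
\cM=\{\vv y(\vv x):=(\vv x,f(\vv x)):\vv x\in\cU\},
$$
where $\cU\subset\R^d$ is an open ball of radius at most $1$ and $f$ is smooth near its closure. Let $H_{\vv x}$ be the Hessian matrix of $f$. Taking $\cU$ small, we may assume that $\nabla f$ is bi-Lipschitz and that there is a subspace $V\subset\R^d$ of dimension $46$ with
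\begin{equation}\label{definite}
|\vv v\cdot H_{\vv x}\vv v|\gg|\vv v|^2\qquad(\vv v\in V,\ \vv x\in\cU).
\end{equation}
Implied constants may depend on $f$, on $\cU$ and on fixed exponents such as $s$. They never depend on denominators or shifts. They depend on a ball $B\subset\cU$ only if this is shown by a subscript.

Given $q\in\N$ and $\bm\theta=(\bm\lambda,\gamma)\in\R^d\times\R$, put $\vv x_{\vv a}=(\vv a+\bm\lambda)/q$ and
$$
N_B(q,\delta,\bm\theta):=\#\big\{(\vv a,b)\in\Z^d\times\Z:\ \vv x_{\vv a}\in B,\ |qf(\vv x_{\vv a})-\gamma-b|<\delta\big\}.
$$
The second ingredient is the following estimate, proved in \S\ref{counting}.

\begin{thm}\label{count}
Let $B$ be a ball with $2B\subset\cU$. For all $q\ge q_0(B)$, all $\delta>0$ and all $\bm\theta$,
$$
N_B(q,\delta,\bm\theta)\ll|B|\,(\delta q^d+q^{d-1}).
$$
\end{thm}

The sphere shows that the term $q^{d-1}$ cannot be reduced. The classical method of Hlawka, and that of \cite{BVVZ}, give essentially $q^{d-1+2/(d+2)}$ in its place. For convex bodies, Guo \cite{Guo} roughly halves the excess in this exponent. For ellipsoids in at least nine variables the sharp exponent is due to Bentkus \& G\"otze \cite{BG}. We adapt their argument to thin slabs on which $f$ is very nearly quadratic.

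\begin{proof}[Proof of the convergence half of Theorem~\ref{main}]
Let $B$ be a ball with $4B\subset\cU$, and suppose that $\vv x\in B$ and that $\vv y(\vv x)$ satisfies \eqref{def} with $q$ large. Convergence implies that $\psi(q)\to0$. Hence $\vv x$ is within $O(\psi(q)/q)$ of a point $\vv x_{\vv a}$ counted by $N_{2B}(q,C\psi(q),\bm\theta_q)$, for a constant $C$. By Theorem~\ref{count}, the $s$-th powers of the radii of the resulting balls have sum
$$
\ll\sum_q\big(\psi(q)q^d+q^{d-1}\big)\Big(\frac{\psi(q)}q\Big)^s\ll\sum_q q^{d-s}\psi(q)^{s+1}+\sum_q q^{d-1-2s}.
$$
The last series accounts for those $q$ with $\psi(q)<1/q$, and it converges as $s>d/2$. The Hausdorff--Cantelli lemma completes the proof.
\end{proof}

\begin{rem}
Theorem~\ref{count} is also central to the divergence half, although there we may assume that $\psi(q)$ is much larger than $1/q$. The reason is that the denominators may cluster. If $q$ and $q'$ both give good approximations to a point, then so does $h=q'-q$, and $h$ may be as small as $1/\psi(q)$. We then need Theorem~\ref{count} for the denominator $h$ with $\delta$ of order $1/h$, and we cannot afford to lose even a logarithm.
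\end{rem}

\section{The general divergence statement}\label{general}

The exponent of convergence of an infinite set $\cQ\subset\N$ is
$$
\nu=\nu(\cQ):=\inf\Big\{t>0:\sum_{q\in\cQ}q^{-t}<\infty\Big\}\in[0,1].
$$

\begin{thm}\label{div}
Let $\cM$ be admissible, let $\Theta$ be arbitrary, and let $\psi$ vanish outside a set $\cQ$ with exponent of convergence $\nu$. Suppose that
\begin{equation}\label{rangenu}
\frac d2+\frac{\nu(d+2)}{n-\nu}<s\le d
\end{equation}
and that $\sum_q q^{d-s}\psi(q)^{s+1}=\infty$. Then $\cH^s(\cS_n(\psi,\Theta)\cap\cM)=\cH^s(\cM)$.
\end{thm}

For $\cQ=\N$ we have $\nu=1$, and \eqref{rangenu} is \eqref{range}. So Theorem~\ref{div} contains the divergence half of Theorem~\ref{main}. It also yields the Borosh--Fraenkel formula on $\cM$.

\begin{cor}\label{cor}
Let $\cM$ be admissible and let $\cQ\subset\N$ be any infinite set, with exponent of convergence $\nu$. Let $\psi(q)=q^{-\tau}$ on $\cQ$ and $\psi=0$ elsewhere, where
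$$
\frac\nu n\le\tau<\frac{d-2\nu}{d+2}.
$$
Then, for every $\Theta$,
$$
\dim\cS_n(\psi,\Theta)\cap\cM=s_0:=\frac{n+\nu}{\tau+1}-1.
$$
The $\cH^{s_0}$-measure of this set is zero or full according as $\sum_{q\in\cQ}q^{-\nu}$ converges or diverges.
\end{cor}

\begin{proof}
The condition on $\tau$ says precisely that $s_0$ satisfies \eqref{rangenu}. The series in \eqref{law} is $\sum_{q\in\cQ}q^{-\nu-(\tau+1)(s-s_0)}$. It converges for $s>s_0$ and diverges for $s<s_0$. Apply Theorem~\ref{div} and the convergence half of Theorem~\ref{main} at and near $s_0$.
\end{proof}

For example, the measure at the critical exponent is full for the primes, where $\nu=1$, and for the $k$-th powers, where $\nu=1/k$.

\begin{rem}\label{sharp}
Neither half of \eqref{law} extends below $d/2$. For convergence, take the unit sphere and $\psi(q)=q^{-\tau}$ with $\tau>1$. The dimension is then $d/(\tau+1)$; see \cite{KMe}. Given $0<s<d/2$, we can choose $\tau$ with $\frac{d+2}{s+1}<\tau+1<\frac ds$. The series then converges although the $\cH^s$-measure is infinite.

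For divergence, take $f(\vv x)=|\vv x|^2$, $\bm\theta_q=(\vv0,\frac1{2q})$ and $\psi(q)=c/q$. The series diverges for every $s\le d/2$. A solution of \eqref{def} would give $(\vv a,b)\in\Z^n$ with $|\vv a|^2-qb-\frac12=O(c)$. So for small $c$ the set $\cS_n(\psi,\Theta)\cap\cM$ is empty.
\end{rem}

\begin{rem}\label{coprime}
In the homogeneous case, Theorems~\ref{main} and~\ref{div} remain true if the approximating points $\vv p/q$ are required to satisfy $\gcd(p_1,\dots,p_n,q)=1$, as in Gallagher's theorem. The one change needed is given after Lemma~\ref{lower}.
\end{rem}

\section{Rational points with a fixed denominator near hypersurfaces}\label{counting}

A real form of odd degree in many variables vanishes on a large subspace. This goes back to Birch \cite{Birch}, and proofs by characteristic classes appear in \cite{BIT,DK}. We include such a proof in order to have an explicit constant.

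\begin{lem}\label{cubic}
Every cubic form on $\R^{46}$ vanishes on a subspace of dimension $9$.
\end{lem}

\begin{proof}
Let $G$ be the associated symmetric trilinear form. We seek unit vectors $\vv v_1,\dots,\vv v_9$ with $\vv v_i\cdot\vv v_j=0$ for $i<j$ and $G(\vv v_i,\vv v_j,\vv v_k)=0$ for $i\le j\le k$. These functions are sections of real line bundles over $(\R\mathrm P^{45})^9$. In the cohomology ring $\mathbb F_2[z_1,\dots,z_9]/(z_1^{46},\dots,z_9^{46})$, the first Stiefel--Whitney classes of the bundles are $z_i+z_j$ and $z_i+z_j+z_k$. If the sections had no common zero, the product of these classes would vanish.

Order monomials lexicographically with $z_1>\dots>z_9$. The variable $z_i$ is the leading term of at most $8$ factors coming from pairs and at most $\binom82=28$ factors coming from triples of distinct indices. It is also the leading term of the $9$ factors coming from the triples $\{i,j,j\}$. So every exponent in the leading monomial of the product is at most $45$, and the product is non-zero.
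\end{proof}

Given a subspace $E\subset\R^d$, write $\vv u=\vv u_E+\vv u_\perp$ for the orthogonal decomposition. Inequality \eqref{mult} below is a version for slabs of the multiplicative inequality of Bentkus \& G\"otze \cite{BG}.

\begin{lem}\label{slab}
Let $\dim E=9$, and let $H$ be a symmetric matrix with entries $O(1)$ such that $|\vv v\cdot H\vv v|\gg|\vv v|^2$ on $E$. Fix $C\ge1$, let $q\ge2C$, and put
$$
L=\sqrt q,\qquad\Sigma=\{\vv u\in\Z^d:|\vv u_E|\le L,\ |\vv u_\perp|\le\sqrt d\}.
$$
If $P$ is any real quadratic polynomial with quadratic part $\vv u\cdot H\vv u/(2q)$, then
$$
\#\{\vv u\in\Sigma:\|P(\vv u)\|\le C/q\}\ll L^9/q.
$$
The implied constant is uniform in $E$, $H$ and $P$.
\end{lem}

\begin{proof}
Define dual norms by
$$
[\vv u]^2=L^{-2}|\vv u_E|^2+|\vv u_\perp|^2,\qquad[\bm\xi]_*^2=L^2|\bm\xi_E|^2+|\bm\xi_\perp|^2,
$$
and note that $[\bm\xi]_*\ge|\bm\xi|$. For $t\in\R$ let
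\begin{align*}
\varphi(t)&=L^{-9}\sup_{\bm\xi\in\R^d}\Big|\sum_{\vv u\in\Z^d}\exp(-\pi[\vv u]^2)\,e\big(\tfrac t2\,\vv u\cdot H\vv u+\bm\xi\cdot\vv u\big)\Big|,\\
Z(t)&=\#\big\{(\vv h,\vv k)\in\Z^{2d}:[\vv h]\le\tfrac1{16},\ [tH\vv h-\vv k]_*\le\tfrac1{16}\big\}.
\end{align*}
Then $\varphi\ll1$. Square the sum, write the two variables as $\vv u$ and $\vv u+\vv h$, and use $[\vv u]^2+[\vv u+\vv h]^2=2[\vv u+\vv h/2]^2+[\vv h]^2/2$. Poisson summation in $\vv u$ gives
\begin{equation}\label{weyl}
\varphi(t)^2\le L^{-9}\sum_{\vv h,\vv k\in\Z^d}\exp\Big(-\frac\pi2\big([\vv h]^2+[tH\vv h-\vv k]_*^2\big)\Big)\ll L^{-9}Z(t).
\end{equation}
For the last step, observe that for $Y\ge1$ the $Y$-th dilate of the convex body defining $Z(t)$ is covered by $O(Y^{2d})$ translates of half that body. Each translate contains at most $Z(t)$ integer points.

Now suppose that $\eta=t-t'\in(0,1]$. Consider all pairs consisting of a point $(\vv h,\vv k)$ counted by $Z(t)$ and a point $(\vv h',\vv k')$ counted by $Z(t')$. Since $\vv h-\vv h'$ takes $O(L^9)$ values, some value is taken $\gg L^{-9}Z(t)Z(t')$ times. Subtract one pair with this value from each such pair. We obtain as many distinct triples $(\vv h,\vv k,\vv k')$ with
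$$
[\vv h]\le\tfrac18,\qquad[tH\vv h-\vv k]_*\le\tfrac18,\qquad[t'H\vv h-\vv k']_*\le\tfrac18.
$$
Here $\vv h$ determines $\vv k$ and $\vv k'$. Hence $Z(t)Z(t')\ll L^9\#\mathcal Y$, where $\mathcal Y$ is the set of $\vv h\in\Z^d$ with $[\vv h]\le\frac18$ and $[\eta H\vv h-\vv k]_*\le\frac14$ for some $\vv k\in\Z^d$.

Split $\mathcal Y$ into $O((1+L\eta)^9)$ parts of diameter at most $c/\eta$, with $c$ a small constant. If $\vv h$ is the difference of two elements of one part, then $|\eta H\vv h|\le\frac14$ and $[\eta H\vv h-\vv k]_*\le\frac12$ for some integer vector $\vv k$. This forces $\vv k=\vv0$, and so $|(H\vv h)_E|\le1/(L\eta)$. As $|\vv h_\perp|\le1$, the hypothesis on $H$ gives $|\vv h_E|\ll1+1/(L\eta)$. Therefore
$$
\#\mathcal Y\ll(1+L\eta)^9\Big(1+\frac1{L\eta}\Big)^9\ll\Big(L\eta+\frac1{L\eta}\Big)^9.
$$
By \eqref{weyl}, it follows that
\begin{equation}\label{mult}
\varphi(t)^2\varphi(t')^2\ll\Big(\eta+\frac1{q\eta}\Big)^9.
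\end{equation}

Let $0<\sigma\ll1$, and consider the integers $|j|\le q/2$ with $\varphi(j/q)\ge\sigma$. By \eqref{mult}, any two of them are at distance either $\ll\sigma^{-4/9}$ or $\gg q\sigma^{4/9}$. So there are $O(\sigma^{-8/9})$ of them. Summing over dyadic $\sigma$ gives $\sum_{|j|\le q/2}\varphi(j/q)\ll1$.

Finally, majorise the indicator function of $\Sigma$ by a multiple of $\exp(-\pi[\vv u]^2)$, and the condition on $P$ by a multiple of the Fej\'er kernel $\sum_{|j|\le J}J^{-2}(J-|j|)e(jP(\vv u))$, where $J=\lfloor q/(2C)\rfloor$. The required count is then $\ll J^{-1}L^9\sum_{|j|\le J}\varphi(j/q)\ll L^9/q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
The interval $(-\delta,\delta)$ is covered by $O(1+\delta q)$ intervals of radius $1/q$. Since $\gamma$ is arbitrary, we may assume that $\delta=1/q$. Then $\vv a$ determines $b$. Let $X$ be the set of $\vv a$ that are counted, and put $L=\sqrt q$. For large $q$, the set $qB-\bm\lambda$ is covered by $O(|B|L^d)$ balls $D$ of radius $L$ centred in it. It is enough to show that $\#(X\cap D)\ll L^d/q$.

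Let $q\vv x_0-\bm\lambda$ be the centre of $D$, and let $G$ be the cubic term in the Taylor expansion of $f$ at $\vv x_0$. By Lemma~\ref{cubic}, $G$ vanishes on a subspace $E\subset V$ of dimension $9$. Define $\Sigma$ as in Lemma~\ref{slab}. Every point of $E$ is within $\sqrt d/2$ of $\Z^d$, so $\#\Sigma\gg L^9$. For $\vv u\in\Sigma$ we have
$$
G(\vv u)=G(\vv u_E)+O(L^2)=O(q).
$$
Let $\vv a\in3D\cap\Z^d$ and $\vv u\in\Sigma$. The points $\vv x_{\vv a}$ and $\vv x_{\vv a+\vv u}$ are within $O(1/L)$ of $\vv x_0$. So the cubic remainder in the expansion of $qf(\vv x_{\vv a}+\vv u/q)$ about $\vv x_{\vv a}$ is $q^{-2}(G(\vv u)+O(L^2))$, and
$$
qf(\vv x_{\vv a+\vv u})=qf(\vv x_{\vv a})+\vv u\cdot\nabla f(\vv x_{\vv a})+\frac{\vv u\cdot H_{\vv x_{\vv a}}\vv u}{2q}+O\Big(\frac1q\Big).
$$
By \eqref{definite} and Lemma~\ref{slab}, for each such $\vv a$ there are $O(L^9/q)$ vectors $\vv u\in\Sigma$ with $\vv a+\vv u\in X$. Every point of $X\cap D$ has $\#\Sigma$ representations as $\vv a+\vv u$. Thus $\#(X\cap D)\,\#\Sigma\ll L^d\cdot L^9/q$, as required.
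\end{proof}

We need a lower bound only in the classical range.

\begin{lem}\label{lower}
Fix $\tau<d/(d+2)$ and a ball $B$ with $2B\subset\cU$. If $q$ is sufficiently large and $\frac12q^{-\tau}\le\delta\le1$, then $N_B(q,\delta,\bm\theta)\gg|B|\delta q^d$ for all $\bm\theta$.
\end{lem}

\begin{proof}
Take smooth functions $w,\chi$ with values in $[0,1]$, supported in $B$ and $(-1,1)$ respectively, with $\int w\gg|B|$ and $\int\chi\gg1$. Then $N_B(q,\delta,\bm\theta)$ is at least
\begin{equation}\label{smooth}
\sum_{\vv a,b}w(\vv x_{\vv a})\chi\Big(\frac{qf(\vv x_{\vv a})-\gamma-b}\delta\Big)=\delta\sum_{j\in\Z}\widehat\chi(\delta j)e(-j\gamma)\sum_{\vv a}w(\vv x_{\vv a})e(jqf(\vv x_{\vv a})).
\end{equation}
The term $j=0$ is asymptotic to $\delta q^d\int w\int\chi$. For $j\ne0$, Poisson summation bounds the inner sum by
$$
q^d\sum_{\vv k\in\Z^d}\Big|\int w(\vv x)\,e\big(q(jf(\vv x)-\vv k\cdot\vv x)\big)\,d\vv x\Big|.
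$$
The integrals with $|\vv k|\ll|j|$ are $O_B((q|j|)^{-d/2})$ by stationary phase \cite[Chapter~VIII]{Stein}. The others are $O_B((q|\vv k|)^{-d-1})$ by integration by parts. So the inner sum is $O_B((q|j|)^{d/2})$, and the terms $j\ne0$ contribute $O_B((q/\delta)^{d/2})=o(\delta q^d)$.
\end{proof}

Suppose that $\bm\theta=\vv0$ and $l\mid q$. The part of \eqref{smooth} with $l\mid(\vv a,b)$ is the same sum formed with $q/l$ and $\delta/l$. For fixed $l$ it is therefore asymptotic to $l^{-n}$ times the whole. For all $l$ it is $O_B(l^{1-d}\delta q^d)$, by Theorem~\ref{count}. M\"obius inversion now shows that Lemma~\ref{lower} holds for the points with $\gcd(\vv a,b,q)=1$. Using only these points in \S\ref{proof} proves Remark~\ref{coprime}.

We shall apply Theorem~\ref{count} through an averaged count in the tangent boxes
$$
\Pi_{\vv x}(\Omega,\delta):=\{(\vv u,v)\in\R^d\times\R:\ |\vv u|\le\Omega,\ |v-\vv u\cdot\nabla f(\vv x)|\le\delta\}.
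$$

\begin{lem}\label{box}
Let $B$ be a ball with $4B\subset\cU$. For all integers $h$ with $|h|\ge h_0(B)$, all $\Omega,\delta>0$ and all $\bm\theta$,
$$
\int_B\#\{\vv p\in\Z^n:h\vv y(\vv x)-\bm\theta-\vv p\in\Pi_{\vv x}(\Omega,\delta)\}\,d\vv x\ll|B|\,\Omega^d\delta\Big(1+\min\Big\{\frac1{|h|\delta},\frac1{\Omega^2}\Big\}\Big).
$$
\end{lem}

\begin{proof}
Let $r$ be the radius of $B$. By symmetry we may assume that $h>0$, and we take $h_0\ge r^{-2}$. Write $\vv p=(\vv a,b)$, $\vv x_{\vv a}=(\vv a+\bm\lambda)/h$ and $\vv u=h(\vv x-\vv x_{\vv a})$. The conditions on $\vv p$ are $|\vv u|\le\Omega$ and $|\Psi_{\vv a}(\vv x)-b|\le\delta$, where
$$
\Psi_{\vv a}(\vv x)=hf(\vv x)-\gamma-\vv u\cdot\nabla f(\vv x),\qquad\nabla\Psi_{\vv a}(\vv x)=-H_{\vv x}\vv u.
$$
For $U=\Omega,\Omega/2,\Omega/4,\dots$ we estimate the contribution of $U/2<|\vv u|\le U$. There $|\nabla\Psi_{\vv a}|\asymp U$, and the second derivatives of $\Psi_{\vv a}$ are $O(h+U)$. Put $\varrho=\min\{r,U/h\}$. For each $\vv a$, the relevant $\vv x$ are covered by $O(1)$ balls of radius $c\varrho$, with $c$ a small constant. On each of these balls some partial derivative of $\Psi_{\vv a}$ has constant sign and size $\asymp U$.

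Suppose first that $\varrho U\ge1$. Integrating in the direction of that derivative, we see that each $\vv a$, taken together with all $b$, contributes $\ll\varrho^{d-1}U^{-1}\delta(1+\varrho U)\ll\varrho^d\delta$. There are $O((hr+U)^d)$ relevant $\vv a$, and $\varrho(hr+U)\le2rU$. So the contribution is $O(|B|U^d\delta)$.

Suppose next that $\varrho U<1$. Since $hr^2\ge1$, this implies $\varrho=U/h<r$, and so $\vv x_{\vv a}\in2B$. By Taylor's formula, $\Psi_{\vv a}(\vv x)=hf(\vv x_{\vv a})-\gamma+O(U^2/h)$. Theorem~\ref{count} therefore shows that the number of relevant $\vv p$ is $\ll|B|h^d(\delta+U^2/h+1/h)$. Each of them contributes $\ll\varrho^d\min\{1,\delta h/U^2\}$.

In both cases the contribution is $\ll|B|U^d(\delta+\min\{1/h,\delta/U^2\})$. Summing over $U$ proves the lemma.
\end{proof}

\section{Proof of the divergence theorem}\label{proof}

Let $\psi$, $\cQ$ and $s$ be as in Theorem~\ref{div}, and put $M_q=q^{d-s}\psi(q)^{s+1}$. Given $\varepsilon>0$, define $\tau$ by $1+\tau=(n+\nu+\varepsilon)/(s+1)$. By \eqref{rangenu}, we can fix $\varepsilon\in(0,\frac12)$ so small that
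\begin{equation}\label{eps}
\nu+\tau-\tfrac d2(1-\tau)+(2d+2)\varepsilon<0.
\end{equation}
In particular $\tau<d/(d+2)$. Decreasing $\psi$ so as to replace $M_q$ by $\min\{M_q,1\}$ preserves divergence. So does deleting from $\cQ$ those $q$ with $M_q<q^{-\nu-\varepsilon}$. Hence we may assume that $\sum_{q\in\cQ}M_q=\infty$ and that
\begin{equation}\label{sizes}
q^{-\nu-\varepsilon}\le M_q\le1,\qquad q^{-\tau}\le\psi(q)\le1\qquad(q\in\cQ).
\end{equation}
For $q\in\cQ$ we use the abbreviations
$$
\psi=\psi(q),\qquad M=M_q,\qquad R=q/\psi,\qquad\rho=R^{-s/d},\qquad\omega=q\rho,
$$
with primes attached for a second denominator $q'$. Since $d/2<s\le d$,
\begin{equation}\label{rel}
M=\omega^d\psi,\qquad q\rho^2\le\psi,\qquad1\le\omega/\psi\le R^{1/2}.
\end{equation}

Fix an even Schwartz function $\Phi\ge0$ on $\R^d\times\R$ such that $\Phi(\vv u,v)\ge1$ for $|\vv u|,|v|\le1$ and $\widehat\Phi$ is supported in the unit ball. Define
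$$
F_q(\vv x)=\sum_{\vv p\in\Z^n}\Phi\Big(\frac{\vv u}\omega,\frac{v-\vv u\cdot\nabla f(\vv x)}\psi\Big),\qquad\text{where }(\vv u,v)=q\vv y(\vv x)-\bm\theta_q-\vv p.
$$
The heart of the proof is the following quasi-independence estimate. It is essential that the first implied constant is independent of $B$.

\begin{prop}\label{second}
Let $B$ be a ball with $8B\subset\cU$. For every finite set $\cF\subset\cQ$ whose elements are large enough in terms of $B$,
$$
\int_B\Big(\sum_{q\in\cF}F_q\Big)^2\le O\Big(|B|\Big(\sum_{q\in\cF}M_q\Big)^2\Big)+O_B\Big(\sum_{q\in\cF}M_q\Big).
$$
\end{prop}

\begin{proof}
For $\vv k=(k_1,\dots,k_d,j)\in\Z^n$, let $\bm\zeta=(k_1,\dots,k_d)+j\nabla f(\vv x)$ be the gradient of $\vv k\cdot\vv y(\vv x)$. Poisson summation gives
\begin{equation}\label{poisson}
F_q(\vv x)=M\sum_{\vv k\in\Z^n}\widehat\Phi(\omega\bm\zeta,\psi j)\,e\big(\vv k\cdot(q\vv y(\vv x)-\bm\theta_q)\big).
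\end{equation}
Only terms with $|j|\le1/\psi$ and $|\vv k|\ll1/\psi$ occur, and we restrict all sums to these. Take a smooth $w$ with $\vv1_B\le w\le\vv1_{2B}$. For $q,q'\in\cF$ we have
\begin{equation}\label{pair}
\int wF_qF_{q'}=MM'\sum_{\vv k,\vv k'}I(\vv k,\vv k'),
\end{equation}
where
$$
I(\vv k,\vv k')=\int w\,\widehat\Phi(\omega\bm\zeta,\psi j)\,\widehat\Phi(\omega'\bm\zeta',\psi'j')\,e\big(\vv k\cdot(q\vv y-\bm\theta_q)+\vv k'\cdot(q'\vv y-\bm\theta_{q'})\big)\,d\vv x.
$$
Clearly $0\le I(\vv0,\vv0)\ll|B|$. We sort the other terms by the rank of the pair $(\vv k,\vv k')$. By symmetry we assume that $R\le R'$.

\medskip\noindent\emph{Step 1: reduction to a convex body in the plane.}
Put $\Xi=R'^{1/2+\varepsilon}$. The phase $\phi$ in $I(\vv k,\vv k')$ has gradient $q\bm\zeta+q'\bm\zeta'$, and its derivatives of positive order are $O(R')$. By \eqref{rel}, the derivatives of order $i$ of the amplitude are $O_B(R'^{i/2})$. The same holds for a smooth cut-off function of $\nabla\phi/\Xi$. Where $|\nabla\phi|\ge\Xi/2$, the derivatives of order $i$ of $\nabla\phi/|\nabla\phi|^2$ are $O(\Xi^{-1}R'^{i/2})$. So in that region each integration by parts gains a factor $R'^{-\varepsilon}$.

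We estimate the rest of the integral trivially, after the substitution $\vv z=\nabla f(\vv x)$. This gives
\begin{equation}\label{IJ}
|I(\vv k,\vv k')|\le O(J(\vv k,\vv k'))+O_B(R'^{-2n-1}),
\end{equation}
where, for a fixed large integer $C$,
\begin{align*}
J(\vv k,\vv k')&=\big|\{\vv z\in[-C,C]^d:(k_i+jz_i,\,k_i'+j'z_i)\in\cK\text{ for }1\le i\le d\}\big|,\\
\cK&=\{(X,X')\in\R^2:|X|\le1/\omega,\ |X'|\le1/\omega',\ |qX+q'X'|\le\Xi\}.
\end{align*}
There are $O(R'^{2n})$ pairs $(\vv k,\vv k')$, so the last terms in \eqref{IJ} have sum $O_B(1/q')$.

The area $A$ of $\cK$ is at most $4\Xi/(\omega q')$ and at most $4\Xi/(\omega'q)$. If $q\le q'$ we use the first bound. If $q>q'$ we use the second, and note that then $\psi\ge\psi'$. In both cases \eqref{eps}, \eqref{sizes} and \eqref{rel} give
\begin{equation}\label{area}
\frac{A^d}{\psi\psi'}\ll\frac{q'^{\,\nu+\varepsilon}}{\psi'}\Big(\frac\Xi{q'}\Big)^d\le q'^{\,\nu+\tau-\frac d2(1-\tau)+(2d+1)\varepsilon}\le q'^{-\varepsilon}.
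\end{equation}
We shall twice use the following standard fact. If a symmetric convex body in $\R^2$ contains two linearly independent integer points, then the number of integer points in it is at most a constant times its area.

\medskip\noindent\emph{Step 2: pairs of rank two.}
We claim that, for each $(j,j')$, the sum of $J$ over pairs of rank two is $O(A^d)$. If $j=j'=0$, all the points $(k_i,k_i')$ lie in $\cK$ and two of them are independent, so the claim follows from the fact above.

Otherwise, apply an element of $\mathrm{SL}_2(\Z)$ to $\cK$, to $(j,j')$ and to each $(k_i,k_i')$, so that $(j,j')$ becomes $(g,0)$ with $g\ge1$. The rank is now two exactly when some $k_i'$ is non-zero. Let $\ell(t)$ be the length of the horizontal chord at height $t$ of the transformed body. The sum of $J$ over $k_1,\dots,k_d$ is at most $\prod_i2C\ell(k_i')$. The function $\ell$ is even, is non-increasing in $|t|$, and has integral $A$. Hence $\sum_{t\in\Z\setminus\{0\}}\ell(t)\le A$. If $\ell(1)=0$, the pairs of rank two contribute nothing. If $\ell(1)>0$, convexity gives $\ell(0)\le A$. This proves the claim.

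There are $O(1/(\psi\psi'))$ choices of $(j,j')$. By \eqref{area}, the sum of $J$ over all pairs of rank two is $O(q'^{-\varepsilon})$.

\medskip\noindent\emph{Step 3: all but three directions of rank one.}
A pair of rank one has the form $(\alpha\vv m,\beta\vv m)$. Here $(\alpha,\beta)$ is a primitive integer vector, taken up to sign, and $\vv m=(m_1,\dots,m_d,g)\in\Z^n\setminus\{\vv0\}$. Define the real number
$$
T(\alpha,\beta)=\sum_{\vv m\ne\vv0}I(\alpha\vv m,\beta\vv m).
$$
For each fixed $g$ and each $t>0$,
\begin{equation}\label{strip}
\sum_{m_1,\dots,m_d:\ \vv m\ne\vv0}\big|\{\vv z\in[-C,C]^d:|m_i+gz_i|\le t\text{ for all }i\}\big|\ll t^d.
\end{equation}
Suppose that $\alpha\beta\ne0$. Then only $|g|\le(\psi\psi')^{-1/2}$ occur. Let $\kappa$ be the norm on $\R^2$ with unit ball $\cK$. By \eqref{strip},
$$
\sum_{\vv m\ne\vv0}J(\alpha\vv m,\beta\vv m)\ll(\psi\psi')^{-1/2}\kappa(\alpha,\beta)^{-d}.
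$$
Let $\kappa_2$ be the second minimum of $\Z^2$ for this norm. Minkowski's second theorem gives $\kappa_2\gg A^{-1/2}$. For $Y\ge\kappa_2$, there are $O(AY^2)$ integer points of norm at most $Y$. So the sum of $\kappa(\alpha,\beta)^{-d}$ over all primitive directions other than a shortest one is $\ll A\kappa_2^{2-d}\ll A^{d/2}$. By \eqref{area}, those of these directions with $\alpha\beta\ne0$ contribute $O(q'^{-\varepsilon/2})$.

All the errors so far add up to at most $|B|$ once $q'$ is large. We are left with $T(1,0)$, $T(0,1)$ and at most one further term $T(\alpha,\beta)$, in which $\alpha\beta\ne0$.

\medskip\noindent\emph{Step 4: the remaining directions.}
For any primitive $(\alpha,\beta)$ put
$$
h=\alpha q+\beta q',\qquad\Omega=\max\{|\alpha|\omega,|\beta|\omega'\},\qquad\delta=\max\{|\alpha|\psi,|\beta|\psi'\}.
$$
Let $\bm\zeta$ now be the gradient of $\vv m\cdot\vv y(\vv x)$. The product of the two factors $\widehat\Phi$ in $I(\alpha\vv m,\beta\vv m)$ can be written as $\widehat\Phi_1(\Omega\bm\zeta,\delta g)$. The function $\widehat\Phi_1$ has uniformly bounded support and derivatives, so $|\Phi_1(\vv u,v)|\ll(1+|\vv u|+|v|)^{-n-1}$. Add the non-negative term $\vv m=\vv0$ and reverse the Poisson summation in \eqref{poisson}. We obtain
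$$
T(\alpha,\beta)\le\frac1{\Omega^d\delta}\int w\sum_{\vv p\in\Z^n}\Phi_1\Big(\frac{\vv u}\Omega,\frac{v-\vv u\cdot\nabla f(\vv x)}\delta\Big)\,d\vv x,
$$
where $(\vv u,v)=h\vv y(\vv x)-\alpha\bm\theta_q-\beta\bm\theta_{q'}-\vv p$. Put $h_0=h_0(2B)$, and apply Lemma~\ref{box} to $2B$ and the boxes $\Pi_{\vv x}(2^i\Omega,2^i\delta)$ with $i\ge0$. This shows that
\begin{equation}\label{T}
T(\alpha,\beta)\le O\Big(|B|\Big(1+\min\Big\{\frac1{|h|\delta},\frac1{\Omega^2}\Big\}\Big)\Big)\qquad\text{if }|h|\ge h_0.
\end{equation}
Since $q\psi\ge1$ and $q'\psi'\ge1$, both $T(1,0)$ and $T(0,1)$ are at most $O(|B|)$. The same is true of the third term, except in the following two cases:
\begin{itemize}
\item[(a)] $|h|\ge h_0$, $\Omega<1$ and $|h|<1/\delta$;
\item[(b)] $|h|<h_0$.
\end{itemize}
By \eqref{pair}, it remains to show that the sum of $MM'T(\alpha,\beta)$ over the pairs $q,q'$ in these cases is at most $O_B(\sum_{q\in\cF}M_q)$. From $\Omega^2\ge|\alpha\beta|\omega\omega'$ and \eqref{rel} we get
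\begin{equation}\label{gcd}
MM'\Omega^{-d}\le|\alpha\beta|^{-d/2}(MM'\psi\psi')^{1/2}.
\end{equation}

In case (a), \eqref{T} gives $T(\alpha,\beta)\le O(\Omega^{-d})$. So, by \eqref{gcd},
$$
MM'T(\alpha,\beta)\le O\big(|\alpha\beta|^{-d/2}(M\psi+M'\psi')\big).
$$
Here $|\alpha q+\beta q'|<\min\{1/\psi,1/\psi'\}$. For fixed $(\alpha,\beta)$, each $q$ is therefore paired with $O(1/\psi)$ values of $q'$, and each $q'$ with $O(1/\psi')$ values of $q$.

In case (b), the support of the amplitude and \eqref{strip} give $|T(\alpha,\beta)|\ll(\psi\psi')^{-1/2}\Omega^{-d}$. So, by \eqref{gcd},
$$
MM'|T(\alpha,\beta)|\ll|\alpha\beta|^{-d/2}(M+M').
$$
For fixed $(\alpha,\beta)$, each of $q,q'$ determines the other up to $O(h_0)$ choices.

In both cases a fixed $(\alpha,\beta)$ contributes at most $O_B(|\alpha\beta|^{-d/2}\sum_{q\in\cF}M_q)$. As $\sum_{\alpha\beta\ne0}|\alpha\beta|^{-d/2}$ converges, the proposition follows.
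\end{proof}

\begin{proof}[Proof of Theorem~\ref{div}]
Fix a small constant $c\in(0,1)$. For $q\in\cQ$ write $\bm\theta_q=(\bm\lambda,\gamma)$, and consider the points $\vv p=(\vv a,b)\in\Z^n$ with
\begin{equation}\label{near}
\vv x_{\vv a}\in\cU,\qquad|qf(\vv x_{\vv a})-\gamma-b|<\psi/2.
\end{equation}
Let $g_q(\vv x)$ be the number of these for which $\vv x\in B(\vv x_{\vv a},c\rho)$. For such $\vv x\in\cU$, Taylor's formula and the inequality $q\rho^2\le\psi$ show that $q\vv y(\vv x)-\bm\theta_q-\vv p\in\Pi_{\vv x}(\omega,\psi)$. Thus $g_q\le F_q$ on $\cU$.

Let $B$ be a ball with $8B\subset\cU$. For large $q$, Lemma~\ref{lower} gives
$$
\int_Bg_q\gg\rho^dN_{\frac12B}(q,\psi/2,\bm\theta_q)\gg|B|M_q.
$$
By divergence, we can choose a finite set $\cF\subset\cQ$ for which both $\min\cF$ and $\sum_{q\in\cF}M_q$ are as large as we please. Proposition~\ref{second} and the Cauchy--Schwarz inequality then give
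$$
\Big|B\cap\bigcup_{q\in\cF}\{g_q>0\}\Big|\ge\frac{\big(\int_B\sum_{q\in\cF}g_q\big)^2}{\int_B\big(\sum_{q\in\cF}F_q\big)^2}\gg|B|.
$$
It follows that the $\limsup$ of the balls $B(\vv x_{\vv a},c\rho)$ meets $B$ in measure $\gg|B|$, with a constant independent of $B$. By the Lebesgue density theorem, this $\limsup$ has full measure in $\cU$.

Let $W$ be the $\limsup$ of the balls $B(\vv x_{\vv a},c^{d/s}\psi/q)$. Since $(c^{d/s}\psi/q)^{s/d}=c\rho$, Theorem~\ref{mtp} shows that $\cH^s(W\cap B)=\cH^s(B)$ for every ball $B\subset\cU$. If $c$ is small enough, \eqref{near} and the mean value theorem show that $\vv y(\vv x)$ satisfies \eqref{def} for all $\vv x\in\cU\cap B(\vv x_{\vv a},c^{d/s}\psi/q)$. Each $q$ gives only finitely many balls, so
$$
\vv y(W\cap\cU)\subset\cS_n(\psi,\Theta)\cap\cM.
$$
As $\vv x\mapsto\vv y(\vv x)$ is bi-Lipschitz, Theorem~\ref{div} follows, and with it Theorem~\ref{main}.
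\end{proof}

\section{Concluding comments}

The argument has the same outline as that of \cite{BLVV}: a full measure statement for enlarged balls, followed by mass transference. Replacing the Dirichlet type theorem by Proposition~\ref{second} removes every condition on $\psi$ and on the shifts. The price is curvature and a large dimension. Several questions remain.

\medskip\noindent\emph{Problem 1.} Does the divergence half of Theorem~\ref{main} hold for all $s>d/2$? We have not been able to prove this. The restriction \eqref{range} comes from \eqref{area}, where the frequencies of rank two are summed without cancellation.

\medskip\noindent\emph{Problem 2.} How far can the dimension be lowered? The number $46$ enters only through Theorem~\ref{count}. The rest of the proof applies to any hypersurface of dimension $d\ge4$ with non-vanishing Gaussian curvature that satisfies this count. Planar curves appear to need a different idea.

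\medskip\noindent\emph{Problem 3.} Is there an analogue of Theorem~\ref{main} for suitably curved manifolds of codimension $m\ge2$? A natural first step is to show that, for a fixed denominator $q$, the number of points within $\delta/q$ of the manifold is $O(q^d(\delta+1/q)^m)$.

\end{document}
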